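\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Assumption}{Assumption}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{remark}[Lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title{Exact escape of mass for centered triangular random walks\\ on the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random walks on homogeneous spaces are known to equidistribute when the acting group is semisimple, when it is unipotent, and when it is parabolic with an expanding drift. We settle the critical case of zero drift for the group of upper triangular matrices acting on $\SL_d(\R)/\SL_d(\Z)$, for all $d\ge2$ and all non-degenerate compactly supported step distributions. Uniformly in the starting point, the law at time $n$ is asymptotic to a multiple of Haar measure, and the multiple is given by a last passage percolation formula. Equidistribution holds if and only if the starting point satisfies a Diophantine condition of Roth type. From an algebraic starting point the laws always converge, and the surviving mass is an explicit Brownian probability. For an isotropic walk started at $\Z^d$ it equals $1/d$.
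\end{abstract}

\section{Introduction}

Random walks on homogeneous spaces have become a standard tool for describing orbit closures of thin groups and for studying Diophantine approximation on fractals. Two questions are basic: whether mass escapes to infinity, and how the remaining mass is distributed. For walks with semisimple Zariski closure they were answered by Eskin and Margulis \cite{EM} and by Benoist and Quint \cite{BQ12,BQ13}; see also \cite{BS}. For unipotent walks we refer to Breuillard \cite{Br} and to B\'enard and Breuillard \cite{BB}. Walks on parabolic subgroups were studied by Simmons and Weiss \cite{SW}, by Prohaska, Sert and Shi \cite{PSS}, and with rates by B\'enard, He and Zhang \cite{BHZ}. These three works require a drift that expands vectors exponentially fast. Aggarwal and Ghosh \cite{AG} treat certain walks that also have a contracting direction.

This paper concerns the walk
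\begin{equation}\label{walk}
x_n=g_n\cdots g_1x,\qquad x\in X:=\SL_d(\R)/\SL_d(\Z),
\end{equation}
where $g_1,g_2,\dots$ are i.i.d.\ upper triangular matrices. Its drift is the vector $(E\log (g_1)_{ii})_{i\le d}$. Suppose that the drift lies in Shi's expanding cone \cite{Shi},
\begin{equation}\label{cone}
\cC:=\{s\in\R^d:\ s_1+\dots+s_d=0,\ \ s_1+\dots+s_j>0\text{ for }1\le j<d\},
\end{equation}
and that the unipotent parts are non-degenerate. Then by \cite{PSS} no mass escapes, and every trajectory almost surely equidistributes in its orbit closure. If the drift lies outside the closure of $\cC$, the walk started at $\Z^d$ diverges, because one of the sublattices $\Z^j$ is contracted. Zero drift is critical, and it is the case of every symmetric walk. To our knowledge both questions have been open there, even for $d=2$.

We answer them for every starting point. The answer differs from those in the settings above: a proportion of the mass strictly between $0$ and $1$ may escape, and the proportion depends on the Diophantine properties of $x$. Theorem \ref{T1} shows that the law of $x_n$ is asymptotic to $\theta_n(x)$ times Haar measure, where $\theta_n(x)$ is explicit and involves only $x$ and the diagonals of the steps. No averaging over $n$ is needed. Theorem \ref{T2} characterizes the points with $\theta_n(x)\to1$. Theorem \ref{T3} computes $\lim\theta_n(x)$ for all algebraic $x$.

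The earlier methods do not apply directly. All Lyapunov exponents vanish, so the contracted height functions of \cite{EM,BQ12,PSS} are unavailable. The group has exponential growth, and the steps may take finitely many values, so the local limit theorems behind \cite{Br,BB} are unavailable too. We use instead that a minor of $g_n\cdots g_1$ is an iterated exponential functional of a centered random walk, whose size is that of its largest term. For Brownian motion this link between triangular matrices and last passage values is well known \cite{BJ,BBO}. We establish it conditionally on an environment, taking the remaining randomness from permutations of neighbouring steps, a device used for unipotent walks in \cite{DH,BB}. We then control all sublattices at once through submodularity of covolumes, in the tradition of \cite{EMM,KM98}, and remove the logarithmic losses by an induction on the remaining time.

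Section \ref{S2} fixes notation and assumptions. Section \ref{S3} states the asymptotic formula, and Section \ref{S4} the results on the starting point. Section \ref{S5} applies them to the modular surface and to some explicit lattices. All proofs are collected in Section \ref{S6}.

\section{Preliminaries and standing assumptions}\label{S2}

Fix $d\ge2$ and write $[j]:=\{1,\dots,j\}$. We identify $X$ with the space of unimodular lattices in $\R^d$ and denote its Haar probability measure by $m_X$. Convergence of measures on $X$ is vague convergence, that is, convergence against $C_c(X)$.

Let $B\subset\SL_d(\R)$ be the group of upper triangular matrices with positive diagonal, and $U$ its unipotent subgroup. Put $\fa:=\{s\in\R^d:\sum s_i=0\}$ and $e^s:=\mathrm{diag}(e^{s_1},\dots,e^{s_d})$. The map $\sigma(g):=(\log g_{ii})_{i\le d}$ is a homomorphism $B\to\fa$. The steps in \eqref{walk} have law $\mu$, and
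$$
g_{k,n}:=g_n\cdots g_{k+1},\qquad S_n:=\sigma(g_{0,n}).
$$
We extend $S$ to real times by linear interpolation. The following is in force everywhere.

\begin{Assumption}\label{A}
\begin{enumerate}
\item[(a)] $\mu$ is a compactly supported probability measure on $B$.
\item[(b)] $\sigma(g_1)$ has mean zero, and its covariance $\Sigma$ is non-degenerate on $\fa$.
\item[(c)] For each $i<d$ there are $g,g'\in\operatorname{supp}\mu$ with $(gg')_{i,i+1}\ne(g'g)_{i,i+1}$.
\end{enumerate}
\end{Assumption}

This holds, for instance, if $\mu$ is symmetric and its support is compact and generates a dense subgroup of $B$.

For $I\subset[d]$ with $|I|=j\in[d-1]$, let $e_I$ be the corresponding basis vector of $\bigwedge^j\R^d$, and let $v_I$ be the corresponding coordinate of $v\in\bigwedge^j\R^d$. For $s\in\fa$ put $s(I):=\sum_{i\in I}s_i$. For sets of equal size write $J\preceq I$ if $|J\cap[i]|\ge|I\cap[i]|$ for all $i$. This order has least element $[j]$ and is graded by the \emph{level} $r(I):=\sum_{i\in I}i-j(j+1)/2\le d^2$. One descends a single level by replacing some $i+1\in I$ with $i\notin I$.

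The \emph{last passage value} of a continuous path $\varphi:[t',t'']\to\fa$ is
\begin{equation}\label{LPP}
L_\varphi(I):=\max\sum_{l=0}^{r}\big(\varphi(t_{l+1})-\varphi(t_l)\big)(I_l).
\end{equation}
The maximum is over \emph{routes}, that is, chains $I=I_0\succ\dots\succ I_r=[j]$ together with times $t'=t_0\le\dots\le t_{r+1}=t''$. Since times may coincide, we may assume that the chain descends one level at a time. The following facts are immediate. The map $\varphi\mapsto L_\varphi(I)$ is Lipschitz for the supremum norm. If $s=\varphi(t'')-\varphi(t')$, then
\begin{equation}\label{mono}
L_\varphi(I)\ge L_\varphi(J)\ge s(J)\ \text{ for }J\preceq I,\qquad
L_\varphi(I)=\max_{J\preceq I}s(J)\ \text{ for affine }\varphi .
\end{equation}
We write $L_{k,n}$ for the last passage values of $S$ on $[k,n]$, and
$$
\Phi_{k,n}(v):=\max_{|I|=j}\big(\log|v_I|+L_{k,n}(I)\big),\qquad 0\ne v\in{\textstyle\bigwedge^j}\R^d .
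$$

A subspace $W\subset\R^d$ is \emph{$x$-rational} if it is spanned by $W\cap x$. The exterior product $w$ of a basis of $W\cap x$ is then defined up to sign, and its Euclidean norm $|w|$ is the covolume of $W\cap x$. Let $\cW(x)$ be the set of these $w$ for $1\le\dim W\le d-1$; we call $\dim W$ the rank of $w$. By Mahler's criterion the sets
$$
X_M:=\{x\in X:\ |w|\ge e^{-M}\text{ for all }w\in\cW(x)\}
$$
are compact, and every compact subset of $X$ lies in one of them.

\section{The surviving mass}\label{S3}

Define
\begin{equation}\label{theta}
\Psi_{k,n}(x):=\min_{w\in\cW(x)}\Phi_{k,n}(w),\qquad \theta_n(x):=P\big[\Psi_{0,n}(x)>0\big].
\end{equation}
The minimum exists because $\cW(x)$ has finitely many points in each bounded set.

\begin{Theorem}\label{T1}
Under Assumption \ref{A}, for every $f\in C_c(X)$,
$$
\sup_{x\in X}\Big|Ef(g_n\cdots g_1x)-\theta_n(x)\int f\,dm_X\Big|\to0\qquad\text{as }n\to\infty .
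$$
\end{Theorem}

\begin{remark}
The number $\theta_n(x)$ depends on $\mu$ only through the law of the diagonal. The proof shows that the events $\{x_n\in X_M\}$ and $\{\Psi_{0,n}(x)>0\}$ asymptotically coincide, as $n\to\infty$ and then $M\to\infty$. Thus the diagonals of the steps decide whether the walk is in the cusp at time $n$.
\end{remark}

\section{Diophantine and algebraic starting points}\label{S4}

For $s\in\fa$ put
$$
\psi_x(s):=\min_{w\in\cW(x)}\ \max_{I,J:\,J\preceq I}\big(\log|w_I|+s(J)\big).
$$
We say that $x$ is \emph{of Roth type} if $\liminf_{|s|\to\infty}\psi_x(s)/|s|\ge0$. Proposition \ref{P1} explains the name.

\begin{Theorem}\label{T2}
Under Assumption \ref{A}, the following are equivalent for $x\in X$.
\begin{enumerate}
\item[(a)] The law of $x_n$ converges to $m_X$.
\item[(b)] The laws of $x_n$, $n\ge1$, are tight.
\item[(c)] $x$ is of Roth type.
\end{enumerate}
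\end{Theorem}

\begin{remark}
Condition (c) does not involve $\mu$. Taking $J=I$ shows that it holds whenever $e^sx\in X_{o(|s|)}$ as $|s|\to\infty$. This covers all lattices with a bounded diagonal orbit and, by the Borel--Cantelli lemma, $m_X$-almost all lattices.
\end{remark}

Let $F_i:=\operatorname{span}(e_1,\dots,e_i)$. The Schubert position of a subspace $W$ is $I(W):=\{i:W\cap F_i\ne W\cap F_{i-1}\}$. Let $\cI(x)$ be the finite set of positions of the proper non-zero $x$-rational subspaces. With $(Z(t))_{0\le t\le1}$ a Brownian motion in $\fa$ of covariance $\Sigma$, put
$$
\theta(x):=P\big[L_Z(I)>0\text{ for all }I\in\cI(x)\big].
$$
We call $x$ \emph{algebraic} if $x=h\Z^d$ for some $h\in\SL_d(\R)$ with algebraic entries.

\begin{Theorem}\label{T3}
Suppose that Assumption \ref{A} holds.
\begin{enumerate}
\item[(a)] \textup{(\textbf{Arbitrary points})} For every $x\in X$,
$$
0<P[Z(1)\in\cC]\le\liminf_{n\to\infty}\theta_n(x)\le\limsup_{n\to\infty}\theta_n(x)\le\theta(x).
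$$
\item[(b)] \textup{(\textbf{Algebraic points})} If $x$ is algebraic, the law of $x_n$ converges to $\theta(x)\,m_X$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{C1}
An algebraic $x$ satisfies the conditions of Theorem \ref{T2} if and only if
\begin{equation}\label{pencil}
\dim(W\cap F_i)\le\frac id\dim W\qquad\text{for all $x$-rational $W$ and all }i\in[d].
\end{equation}
\end{Corollary}

Inequalities of the form \eqref{pencil} also govern extremality of manifolds of matrices, through the constraining pencils of \cite{ABRS}.

\section{Applications}\label{S5}

\subsection{The modular surface}

Let $d=2$, so that $B$ is the affine group of the line. For $\xi\in\R$ let $x_\xi:=\{(q,q\xi-p):p,q\in\Z\}$. Write $S_n=(Y_n,-Y_n)$.

\begin{Proposition}\label{P1}
We have
\begin{equation}\label{d2}
1-\theta_n(x_\xi)=P\Big[\exists\,(p,q)\in\Z^2\setminus\{0\}:\ |q|\le e^{-Y_n},\ |q\xi-p|\le e^{2\min_{0\le k\le n}Y_k-Y_n}\Big].
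\end{equation}
\begin{enumerate}
\item[(a)] The walk started at $x_\xi$ converges in law to $m_X$ if and only if $\xi$ is irrational with irrationality exponent $2$.
\item[(b)] If $\xi$ is rational, its laws converge to $\frac12m_X$.
\item[(c)] If $\xi$ is a Liouville number, then $\liminf_n\theta_n(x_\xi)=\frac12$.
\end{enumerate}
\end{Proposition}

By (a), Roth's theorem is equivalent to equidistribution from $x_\xi$ for every algebraic irrational $\xi$.

\subsection{The integer lattice and an example in dimension three}

Call $\mu$ \emph{isotropic} if $\Sigma$ is a multiple of the identity of $\fa$. An example satisfying Assumption \ref{A} is the uniform measure on the elementary matrices $\mathrm{Id}\pm E_{i,i+1}$ together with the diagonal matrices $e^{(\log2)(e_i-e_k)}$, $i\ne k$.

\begin{Proposition}\label{P2}
\begin{enumerate}
\item[(a)] If $x=\Z^d$, the law of $x_n$ converges to $P[Z(1)\in\cC]\,m_X$. For isotropic $\mu$ the limit is $\frac1d\,m_X$.
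\item[(b)] Let $d=3$ and $x=h\Z^3$, where $h^{-1}$ has columns $(1,\sqrt2,\sqrt3)$, $(0,0,1)$, $(0,-1,0)$. For isotropic $\mu$ the law of $x_n$ converges to $\big(\frac56+\frac{\sqrt3}{4\pi}\big)m_X$.
\end{enumerate}
\end{Proposition}

In (b) mass escapes although no proper non-zero $x$-rational subspace is $B$-invariant.

\section{Proofs}\label{S6}

Unless stated otherwise, $C$ denotes constants that depend only on $\mu$ and may change between occurrences. We begin with three deterministic bounds. For $k\le l\le n$ and $v\neq0$,
\begin{align}
\Phi_{l,n}(g_{k,l}v)&\le\Phi_{k,n}(v)+C\log(2+l-k),\label{up}\\
|\Phi_{l,n}(g_{k,l}v)-\Phi_{k,n}(v)|&\le C(l-k),\qquad\quad \big|\Phi_{n,n}(v)-\log|v|\big|\le C.\label{step}
\end{align}
Indeed, the $(J,I)$ entry of $g\in\operatorname{supp}\mu$ acting on $\bigwedge^j\R^d$ is bounded, vanishes unless $J\preceq I$, and equals $e^{\sigma(g)(I)}$ if $J=I$. So the $(J,I)$ entry of $g_{k,l}$ is a sum over at most $C(1+l-k)^{d^2}$ sequences $I=I_k\succeq\dots\succeq I_l=J$. Each term is at most $Ce^{\lambda}$ in modulus, where $\lambda=\sum_{k<t\le l}\sigma(g_t)(I_t)$, and $\lambda+L_{l,n}(J)\le L_{k,n}(I)$. This gives \eqref{up}.

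For the first bound in \eqref{step} it suffices to take $l=k+1$. Then $|L_{k,n}-L_{k+1,n}|\le C$. Since $L_{k+1,n}(I)$ is monotone in $I$, applying $g_{k+1}$ or its inverse increases $\Phi_{k+1,n}$ by at most $C$. The second bound in \eqref{step} is trivial.

\subsection{Proof of Theorem \ref{T1}}

The proof rests on four lemmas, which are proved in the subsections that follow. The first says that $\Psi$ is rarely close to zero.

\begin{Lemma}\label{LA}
Let $\mathcal V$ be any deterministic set of non-zero vectors in $\bigcup_{0<j<d}\bigwedge^j\R^d$. For $1\le h\le\sqrt n/2$,
$$
P\Big[\big|\inf_{v\in\mathcal V}\Phi_{0,n}(v)\big|\le h\Big]\le\frac{C}{\log(n/h^2)} .
$$
\end{Lemma}

The second is a converse to \eqref{up}. Given an integer $N_0\ge1$, put $\T:=\{0,N_0,2N_0,\dots\}$. We construct the steps by cutting an i.i.d.\ sequence $(\hat g_i)$ of law $\mu$ into blocks of length $N_0$ and reordering each block by an independent uniform permutation. The resulting $(g_i)$ are again i.i.d.\ with law $\mu$. We call $(\hat g_i)$ the \emph{environment}. For $k\in\T$, let $\cF_k$ be generated by the whole environment and by the permutations of the blocks up to time $k$.

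Let $\hat S$, $\hat L$ and $\hat\Phi$ be computed from $(\hat g_i)$. Since $|\hat S-S|\le C$, we have $|\hat\Phi-\Phi|\le C$. Hence \eqref{up} and \eqref{step} also hold with $\hat\Phi$ in place of $\Phi$.

\begin{Lemma}\label{LB}
One can choose $N_0$ so that, for all large $m\in\T$, there is an event $G_m\in\cF_0$ with $P[G_m^c]\le m^{-3}$ and the following property. For every $k\in\T\cap[0,m]$ and every $\cF_k$-measurable $v\ne0$,
$$
P\big[\log|g_{k,m}v|<\hat\Phi_{k,m}(v)-(\log m)^6\ \big|\ \cF_k\big]\le m^{-3}\qquad\text{on }G_m.
$$
\end{Lemma}

Rounding $n$ down to $\T$, we obtain for all large $n$ and all deterministic $v\ne0$
\begin{equation}\label{low}
P\big[\log|g_{0,n}v|<\Phi_{0,n}(v)-2(\log n)^6\big]\le Cn^{-3}.
\end{equation}
The third lemma passes from one vector to all sublattices, and the fourth identifies the limits.

\begin{Lemma}\label{LC}
For all large $m\in\T$ and all $y\in X$,
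$$
P\big[\Psi_{0,m}(y)>0,\ \ \Psi_{k,m}(g_{0,k}y)<-(\log m)^8\text{ for some }k\in\T\cap[0,m]\big]\le 1/m .
$$
\end{Lemma}

\begin{Lemma}\label{LD}
Let $(\nu_\ell)_{\ell\ge0}$ be measures on $X$ of mass at most one with $\nu_\ell=\mu*\nu_{\ell+1}$ for all $\ell$. Then $\nu_0$ is a multiple of $m_X$.
\end{Lemma}

\textbf{Step 1: induction on the remaining time.}
Fix $x$ and $n$, and for $m\le n$ put $\Psi(m):=\Psi_{n-m,n}(x_{n-m})$. For large $m\in\T$ let $m':=N_0\lceil\sqrt m\,\rceil$. Apply Lemma \ref{LC} conditionally on $x_{n-m}$, and Lemma \ref{LA} conditionally on $x_{n-m'}$. This gives
\begin{equation}\label{scale}
P\big[\Psi(m)>0,\ \Psi(m')\le0\big]\le\frac1m+P\big[|\Psi(m')|\le(\log m)^8\big]\le\frac C{\log m}.
\end{equation}
Let $M$ be large and $n\ge M$. Put $m_0:=N_0\lfloor n/N_0\rfloor$ and $m_{i+1}:=m_i'$, and stop at the first $i$ with $m_i\le M$. By \eqref{step}, $|\Psi(m_0)-\Psi_{0,n}(x)|\le C$. So Lemma \ref{LA} gives $P[\Psi_{0,n}(x)>0,\Psi(m_0)\le0]\le C/\log n$.

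At each stage $\log m'\le\frac23\log m$, so the errors \eqref{scale} add up to at most $C/\log M$. If $\Psi(m_i)>0$ at the last stage, then $x_n\in X_{CM}$ by \eqref{step}. Therefore
\begin{equation}\label{in}
P\big[\Psi_{0,n}(x)>0,\ x_n\notin X_{CM}\big]\le C/\log M\qquad(n\ge M,\ x\in X).
\end{equation}

\textbf{Step 2: the mass.}
If $x_n\in X_M$, then $\Psi_{0,n}(x)\ge-M-C\log n$ by \eqref{up} and \eqref{step}. By Lemma \ref{LA}, $P[\Psi_{0,n}(x)\le0,\ x_n\in X_M]\to0$ as $n\to\infty$, uniformly in $x$. With \eqref{in} this yields
\begin{equation}\label{mass}
\lim_{M\to\infty}\limsup_{n\to\infty}\ \sup_{x\in X}\big|P[x_n\in X_M]-\theta_n(x)\big|=0 .
\end{equation}

\textbf{Step 3: the limit.}
Take any $n_i\to\infty$ and $y_i\in X$. Along a subsequence, $\theta_{n_i}(y_i)$ converges to some $\vartheta$, and $\mu^{*(n_i-\ell)}*\delta_{y_i}$ converges to some $\nu_\ell$ for every $\ell\ge0$. As $\mu$ has compact support, $\nu_\ell=\mu*\nu_{\ell+1}$. By \eqref{mass} we have $\nu_0(X)=\vartheta$, so $\nu_0=\vartheta m_X$ by Lemma \ref{LD}. The sequences were arbitrary, and the theorem follows. \hfill$\square$

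\subsection{Proof of Lemma \ref{LA}}

We may assume that $\lambda:=\log(n/h^2)$ is large. Put $Q:=\lceil\lambda^2\rceil$, $K:=\lfloor\sqrt\lambda\rfloor$ and $n_i:=n-\lceil h^2\rceil Q^i$ for $1\le i\le K+1$. Then $n_{K+1}\ge0$. Put $T_i:=n_i-n_{i+1}=(Q-1)(n-n_i)$. Let $\rho\in\fa$ satisfy $\rho_k-\rho_{k+1}=1$ for all $k$, so that $\rho([j])-\rho(I)=r(I)$. For a small $\kappa=\kappa(d)>0$ and $i\le K$, consider the events
\begin{align*}
A_i&:=\big\{|S_{n_{i+1}+t}-S_{n_{i+1}}-t\rho/\sqrt{T_i}|\le\kappa\sqrt{T_i}\ \text{ for }0\le t\le T_i\big\},\\
A_i'&:=\big\{|S_t-S_{n_i}|\le\kappa\sqrt{T_i}\ \text{ for }n_i\le t\le n\big\}.
\end{align*}
The $A_i$ are independent. By Donsker's theorem and the non-degeneracy of $\Sigma$, each has probability at least some $p=p(\mu)>0$. By Kolmogorov's inequality, $A_i'$ fails with probability at most $C/Q$.

Suppose that $A_i\cap A_i'$ holds, and consider a route that has not reached $[j]$ by time $n_i$. Sending it to $[j]$ already at time $n_{i+1}$ increases its value by at least $(1-C_d\kappa)\sqrt{T_i}$, which is positive for small $\kappa$. Thus optimal routes reach $[j]$ by time $n_i$, and
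$$
L_{0,n}(I)=L_{0,n_i}(I)+(S_n-S_{n_i})([j])\qquad\text{whenever }|I|=j .
$$
Consequently the infimum of $\Phi_{0,n}$ over $\mathcal V\cap\bigwedge^j\R^d$ equals $c_{ij}+(S_n-S_{n_i})([j])$, where $c_{ij}\in[-\infty,\infty]$ depends only on the first $n_i$ steps. By the Berry--Esseen theorem, this sum lies in $[-h,h]$ with probability at most $Ch/\sqrt{n-n_i}\le CQ^{-i/2}$. Summing over $i$ and $j$, we bound the probability in the lemma by
$$
(1-p)^K+CK/Q+CQ^{-1/2}\le C/\lambda .\eqno\square
$$

\subsection{Proof of Lemma \ref{LB}}

\textbf{Step 1: good blocks.}
For $g\in B$ put
$$
\eta(g):=(g_{i,i+1}/g_{ii})_{i<d}\in\R^{d-1},\qquad\Delta(g):=\mathrm{diag}(g_{i+1,i+1}/g_{ii})_{i<d}.
$$
Then $\eta(gg')=\eta(g')+\Delta(g')\eta(g)$, and $\Delta$ of a product does not depend on the order of the factors. For a finite tuple $\mathbf g$, let $\mathbf g^\pi$ be the product of its entries in the order $\pi$. Let $V(\mathbf g)$ be the span of the differences $\eta(\mathbf g^\pi)-\eta(\mathbf g^{\pi'})$. The product rule gives
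$$
V(\mathbf g,g)\supset V(\mathbf g)+\Delta(g)V(\mathbf g),\qquad V(\mathbf g,g,g')\supset V(\mathbf g)+V(g,g').
$$
Choose $\mathbf g$ with entries in $\operatorname{supp}\mu$ so that $\dim V(\mathbf g)$ is maximal, and let $N_0$ be its length. Then $V(\mathbf g)$ is invariant under all $\Delta(g)$, $g\in\operatorname{supp}\mu$. By Assumption \ref{A}(b) the diagonal entries of $\Delta$ are distinct functions on $\operatorname{supp}\mu$, so $V(\mathbf g)$ is a coordinate subspace. It contains every $V(g,g')$, so it equals $\R^{d-1}$ by Assumption \ref{A}(c).

Hence $\mathbf g$ has a neighbourhood $\mathcal O$ with the following property. For $\mathbf g'\in\mathcal O$ and $i<d$ there are real numbers $c_\pi$ with
$$
\sum_\pi c_\pi=0,\qquad\sum_\pi c_\pi\,\eta(\mathbf g'^{\,\pi})=e_i,\qquad\sum_\pi|c_\pi|\le C .
$$
Let $D_i:=\sum_\pi c_\pi\bigwedge^j\mathbf g'^{\,\pi}$. All the products $\mathbf g'^{\,\pi}$ have the same diagonal $e^s$. If $J$ arises from $I$ by replacing $i'+1$ with $i'$, their $(J,I)$ minor is $e^{s(J)}\eta_{i'}(\mathbf g'^{\,\pi})$. So $D_i$ has bounded entries, and its $(J,I)$ entry vanishes unless $J\prec I$. If $r(J)=r(I)-1$, this entry is $e^{s(J)}$ when $J$ arises by replacing $i+1$ with $i$, and zero otherwise.

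Call a block of the environment \emph{good} if it lies in $\mathcal O$, which has positive probability. Let $G_m$ be the event that every run of $\lceil(\log m)^2\rceil$ consecutive blocks in $[1,m]$ contains a good block. Then $P[G_m^c]\le m^{-3}$ for large $m$. From now on we work on $G_m$.

\textbf{Step 2: a bound with positive probability.}
We claim that
\begin{equation}\label{pos}
P\big[\log|g_{k,m}v|\ge\hat\Phi_{k,m}(v)-C(\log m)^3\ \big|\ \cF_k\big]\ge p_0:=(N_0!)^{-d^2}.
\end{equation}
If $m-k\le(\log m)^3$, this follows from \eqref{step}. Otherwise choose $I$ to maximize
$$
\log|v_I|+\hat L_{k,m}(I)+r(I)(\log m)^3 .
$$
Put $r:=r(I)$ and $\lambda:=\log|v_I|+\hat L_{k,m}(I)$, so that $\lambda\ge\hat\Phi_{k,m}(v)-d^2(\log m)^3$. Take an optimal route for $\hat L_{k,m}(I)$ with $r$ single descents. Choose $r$ distinct good blocks in $(k,m]$, in increasing order, each within distance $C(\log m)^2$ of the time of the corresponding descent. Fix the permutations of all other blocks.

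In the product $g_{k,m}v$, replace each chosen block by the operator $D_i$ that belongs to its descent. Let $\zeta$ be the $[j]$-coordinate of the result. Expand $\zeta$ as a sum over decreasing sequences from some $I'$ to $[j]$. Every contributing sequence descends strictly at each chosen block, so there are three cases.
\begin{itemize}
\item If $r(I')<r$, there is no such sequence.
\item If $r(I')=r$, each chosen block lowers the level by exactly one, and no other block lowers it. The descents are then the prescribed ones, and reading them backwards from $[j]$ gives $I'=I$. This single term has modulus at least $\exp(\lambda-C(\log m)^2)$.
\item The terms with $r(I')>r$ contribute at most $Cm^{d^2}\exp(\lambda-(\log m)^3)$ in total, by the choice of $I$.
\end{itemize}
Thus $|\zeta|\ge\exp(\lambda-C(\log m)^2)$ for large $m$. On the other hand, $\zeta$ is a linear combination, with bounded coefficients, of the $(N_0!)^r$ values that $(g_{k,m}v)_{[j]}$ takes as the chosen blocks are permuted. One of these values has modulus at least $|\zeta|/C$. This proves \eqref{pos}.

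\textbf{Step 3: amplification.}
Put $R_l:=\hat\Phi_{l,m}(g_{k,l}v)$ for $l\in\T\cap[k,m]$. This process is adapted and has bounded increments. By \eqref{up} and \eqref{step}, $R_l\ge\log|g_{k,m}v|-C\log m$ for all $l$. Apply \eqref{pos} at a stopping time $\tau\le m$ to the vector $g_{k,\tau}v$. For a suitable $h=C(\log m)^3$ we get
$$
P\big[\min_{l\ge\tau}R_l<R_\tau-h\ \big|\ \cF_\tau\big]\le1-p_0 .
$$
Let $\tau_0:=k$, and let $\tau_{i+1}$ be the first $l>\tau_i$ with $R_l<R_{\tau_i}-h$. Then $\tau_i$ exists with conditional probability at most $(1-p_0)^i$. If it does not exist, then $R_m\ge R_k-i(h+C)$. Taking $i=\lceil(\log m)^2\rceil$ completes the proof. \hfill$\square$

\begin{remark}\label{Rblock}
This proof uses neither the centering nor the condition $\det g=1$. Hence \eqref{low} also holds for the diagonal block of the steps indexed by any interval of $[d]$.
\end{remark}

\subsection{Proof of Lemma \ref{LC}}

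All times belong to $\T\cap[0,m]$. Put $t:=(\log m)^7$. For $w\in\cW(y)$ of rank $j$ let
$$
\omega(w):=j(d-j),\qquad R_k(w):=\hat\Phi_{k,m}(g_{0,k}w).
$$
Let $\tau$ be the first $k$ such that $R_k(w)<-\omega(w)t$ for some $w$, with $\tau=\infty$ if there is none. Say that $w$ is \emph{low} at time $k$ if $R_k(w)\le-(\omega(w)-\frac12)t$.

We claim that on $G_m\cap\{k<\tau\}$ at most one $w$ of each rank is low at time $k$. Suppose that $w\ne w'$ are both low and of rank $j$. Let $w_-$ and $w_+$ correspond to the intersection and the sum of the two subspaces. Their ranks are $j-i$ and $j+i$ for some $i\ge1$. In ranks $0$ and $d$ we put $|gw_\pm|=1$ and $R_k=\omega=0$. Then $\omega(w_-)+\omega(w_+)=2\omega(w)-2i^2$, and by \cite[Lemma 5.6]{EMM}
$$
|gw_-|\,|gw_+|\le|gw|\,|gw'|\qquad\text{for all }g\in\SL_d(\R).
$$
By Lemma \ref{LB}, some choice of the permutations after time $k$ gives $\log|g_{0,m}w_\pm|\ge R_k(w_\pm)-(\log m)^6$ for both signs. For this choice, apply \eqref{up} to $w$ and $w'$. Since $k<\tau$, we find
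$$
-(2\omega(w)-2)t\le R_k(w_-)+R_k(w_+)\le R_k(w)+R_k(w')+3(\log m)^6\le-(2\omega(w)-1)t+3(\log m)^6 .
$$
This is false for large $m$, and the claim follows.

The event $\{k<\tau\}$ and the vectors that are low at time $k$ are $\cF_k$-measurable. We may therefore apply Lemma \ref{LB} to each of them. Outside an event of probability $m^{-3}+d(m+1)m^{-3}\le1/m$, we obtain
\begin{equation}\label{track}
\log|g_{0,m}w|\ge R_k(w)-(\log m)^6\qquad\text{whenever $k<\tau$ and $w$ is low at time $k$.}
\end{equation}

Assume \eqref{track} and $\Psi_{0,m}(y)>0$. Then no vector is low at time $0$. Suppose that $\tau<\infty$, let $w$ satisfy $R_\tau(w)<-\omega(w)t$, and let $k$ be the first time at which $w$ is low. Increments are bounded, so $R_k(w)\ge-(\omega(w)-\frac12)t-C$, and in particular $k<\tau$. Now \eqref{track} and \eqref{up} give
$$
-(\omega(w)-\tfrac12)t-C-(\log m)^6\le\log|g_{0,m}w|\le-\omega(w)t+C\log m ,
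$$
which is false for large $m$. So $\tau=\infty$, and $\Psi_{k,m}(g_{0,k}y)\ge-d^2t-C\ge-(\log m)^8$ for all $k$. \hfill$\square$

\subsection{Proof of Lemma \ref{LD}}

\textbf{Step 1: limit measures.}
We start with the classical martingale argument of Furstenberg and of Guivarc'h and Raugi \cite{GR}. Put $p_\ell:=g_1\cdots g_\ell$. For $f\in C_c(X)$, the sequence $M_\ell:=\int f\,d(p_\ell\nu_\ell)$ is a bounded martingale. Hence $p_\ell\nu_\ell$ converges almost surely to a random measure $\nu_\infty$ with mean $\nu_0$. Moreover $\sum_\ell E(M_{\ell+2}-M_\ell)^2<\infty$. By Fubini's theorem, almost surely
\begin{equation}\label{period}
p_\ell\,gg'\,\nu_{\ell+2}\to\nu_\infty\qquad\text{for }\mu\otimes\mu\text{-almost all }(g,g').
\end{equation}

Order the positions $(a,b)$, $a<b$, by decreasing $b$ and then by increasing $a$. Fix $(a,b)$. Let $H$ consist of the elements of $U$ whose off-diagonal entries are supported on the earlier positions. Define $H'$ in the same way, with $(a,b)$ included. Both are closed normal subgroups of $B$, and $H$ is trivial for the first position. We assume that all $\nu_\ell$ are $H$-invariant, and show in Steps 2 and 3 that they are $H'$-invariant.

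\textbf{Step 2: conjugates along a prescribed path.}
In this step all matrices are replaced by their upper left $b\times b$ corners. Write $p_\ell=u_\ell e^{S_\ell}$ with $u_\ell$ unipotent, and $\alpha_i(\ell):=(S_\ell)_i-(S_\ell)_{i+1}$. We have $u_{\ell+1}=u_\ell\,e^{S_\ell}u'e^{-S_\ell}$ with $u'$ unipotent and bounded. By induction on $i'-i$,
\begin{equation}\label{uup}
\log|(u_\ell)_{ii'}|\le\sum_{k=i}^{i'-1}\max_{0\le t\le\ell}\alpha_k(t)+C\log(2+\ell).
\end{equation}
Put $K:=4d+3$ and $\kappa:=1/(4d)$. For $i<b$ let $\varphi_i$ be the piecewise linear function on $[0,3]$ whose values at $0,1,2,3$ are
$$
0,\,1,\,-K,\,-K\quad\text{if }i<b-1,\qquad\qquad 0,\,1,\,-K,\,1\quad\text{if }i=b-1 .
$$
For an integer $T$, let $A_T$ be the event that $|\alpha_i(\ell)-\sqrt T\varphi_i(\ell/T)|\le\kappa\sqrt T$ for all $i<b$ and $\ell\le3T$, and that
\begin{equation}\label{ulow}
\max_{a\le i<b}\log|(u_\ell)_{i,b-1}|\ge\sum_{k=a}^{b-2}\alpha_k(T)-2(\log\ell)^6\qquad\text{for }2T\le\ell\le3T .
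\end{equation}
Inequality \eqref{ulow} is trivial if $a=b-1$. Otherwise it fails with probability $O(T^{-2})$. To see this, apply \eqref{low} and Remark \ref{Rblock} to the interval $[a,b-1]$, the reversed steps $g_\ell,\dots,g_1$ and the vector $e_{b-1}$, and use the route that moves from $b-1$ to $a$ just before the step $g_T$. By Donsker's theorem, $\liminf_TP[A_T]>0$. So with positive probability infinitely many $A_T$ occur.

Suppose that $A_T$ occurs, $T$ is large and $2T\le\ell\le3T$. By \eqref{uup} and the expansion $u^{-1}=\sum_k(\mathrm{Id}-u)^k$, we have $\|u_\ell^{\pm1}\|\le e^{2d\sqrt T}$. Also $(S_\ell)_i-(S_\ell)_{i'}\le-(4d+1)\sqrt T$ whenever $i<i'\le b$ and $(i,i')\ne(b-1,b)$. Put
$$
v_\ell:=e^{\alpha_{b-1}(\ell)}u_\ell e_{b-1}=p_\ell e_{b-1}/(p_\ell)_{bb}.
$$
The last row of $u_\ell^{-1}$ is $e_b^{\top}$. So for every fixed unipotent $z$,
\begin{equation}\label{conj}
p_\ell zp_\ell^{-1}=\mathrm{Id}+z_{b-1,b}\,v_\ell\,e_b^{\top}+O_z\big(e^{-\sqrt T}\big).
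\end{equation}
The same bounds give $|(v_{\ell+1})_a|\le C|(v_\ell)_a|+Ce^{-\sqrt T}$.

The right side of \eqref{ulow} is at least $(b-1-a)(1-\kappa)\sqrt T-o(\sqrt T)$. For $a<i<b$, \eqref{uup} gives $\log|(u_\ell)_{i,b-1}|\le(b-2-a)(1+\kappa)\sqrt T+o(\sqrt T)$. Hence the maximum in \eqref{ulow} is attained at $i=a$, and
$$
|(u_\ell)_{a,b-1}|\ge1,\qquad|(v_\ell)_i|\le e^{-\sqrt T/3}|(v_\ell)_a|\quad\text{for }i>a .
$$
In particular, $|(v_{2T})_a|\to0$ and $|(v_{3T})_a|\to\infty$ along the values of $T$ for which $A_T$ occurs.

\textbf{Step 3: invariance under $U$.}
Suppose that \eqref{period} holds and that infinitely many $A_T$ occur. By Assumption \ref{A}(c) we can choose $g,g'$ so that \eqref{period} holds for both $gg'$ and $g'g$, and $z:=gg'(g'g)^{-1}\in U$ has $z_{b-1,b}\ne0$.

Fix $\varepsilon>0$. For each large $T$ such that $A_T$ occurs, take the first $\ell\ge2T$ with $|(v_\ell)_a|\ge\varepsilon$. Then $\ell\le3T$ and $|(v_\ell)_a|\le C\varepsilon$. The entries $(i,b)$ with $i<a$, and the columns beyond $b$, can be changed freely within a coset of $H$. So by \eqref{conj}, along a subsequence,
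$$
p_\ell zp_\ell^{-1}\in z_\ell H,\qquad z_\ell\to\mathrm{Id}+tE_{ab},\qquad\varepsilon\le|t/z_{b-1,b}|\le C\varepsilon .
$$
The measure $p_\ell g'g\,\nu_{\ell+2}$ is $H$-invariant, so $p_\ell gg'\nu_{\ell+2}=z_\ell\,p_\ell g'g\,\nu_{\ell+2}$. In the limit, $\nu_\infty$ is invariant under $\mathrm{Id}+tE_{ab}$. Its stabilizer is closed and contains $H$, and $\varepsilon$ was arbitrary. Thus $\nu_\infty$ is $H'$-invariant with positive probability.

For each $\ell$ we have $\nu_\infty=p_\ell\nu_\infty^{(\ell)}$, where $\nu_\infty^{(\ell)}$ depends only on $g_{\ell+1},g_{\ell+2},\dots$ and has mean $\nu_\ell$. As $H'$ is normal, $\nu_\infty$ is $H'$-invariant exactly when $\nu_\infty^{(\ell)}$ is. This is therefore a tail event, and it has probability one. Taking means, every $\nu_\ell$ is $H'$-invariant. By induction every $\nu_\ell$ is $U$-invariant.

\textbf{Step 4: conclusion.}
For $\gamma,\gamma'\in B$ we now have $p_\ell\gamma\nu_{\ell+2}=e^{\sigma(\gamma)-\sigma(\gamma')}p_\ell\gamma'\nu_{\ell+2}$. Let $\gamma,\gamma'$ be independent with law $\mu*\mu$. By \eqref{period}, $\nu_\infty$ is invariant under $e^s$ for all $s$ in the closed group generated by the support of $\sigma(\gamma)-\sigma(\gamma')$. So is its mean $\nu_0$. This group spans $\fa$, so it contains some $s$ with $s_1>\dots>s_d$.

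Let $\chi$ be a continuous compactly supported probability density on $U$. Expanding horospheres equidistribute \cite[Proposition 2.2.1]{KM96}: for all $y\in X$ and $f\in C_c(X)$,
$$
\int_U\chi(u)f(e^{ns}uy)\,du\to\int f\,dm_X\qquad\text{as }n\to\infty .
$$
Integrating against $\nu_0$ gives $\int f\,d\nu_0=\nu_0(X)\int f\,dm_X$. \hfill$\square$

\subsection{Proof of Theorem \ref{T2}}

By Theorem \ref{T1}, both (a) and (b) are equivalent to $\theta_n(x)\to1$. By Lemma \ref{LA},
\begin{equation}\label{noatom}
\lim_{\varepsilon\to0}\limsup_{n\to\infty}P\big[|\Psi_{0,n}(x)|\le\varepsilon\sqrt n\,\big]=0 .
\end{equation}
Suppose that $x$ is of Roth type. By \eqref{mono}, $\Psi_{0,n}(x)\ge\psi_x(S_n)$. Since $\psi_x$ is Lipschitz and $S_n/\sqrt n$ is tight, $P[\Psi_{0,n}(x)<-\varepsilon\sqrt n]\to0$ for each $\varepsilon>0$. With \eqref{noatom} this gives $\theta_n(x)\to1$.

Otherwise there are $c>0$ and $s_k\in\fa$ with $|s_k|\to\infty$ and $\psi_x(s_k)\le-c|s_k|$. We may assume that $s_k/|s_k|$ converges. Put $n_k:=\lceil|s_k|^2\rceil$ and fix $\delta>0$. By Donsker's theorem, the event $\sup_{t\le n_k}|S_t-ts_k/n_k|\le\delta|s_k|$ has probability bounded below for large $k$. On this event, \eqref{mono} gives $\Psi_{0,n_k}(x)\le\psi_x(s_k)+C\delta|s_k|$, which is negative if $\delta$ is small. So $\theta_n(x)$ does not tend to $1$. \hfill$\square$

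\subsection{Proof of Theorem \ref{T3}(a)}

If $w\in\cW(x)$ corresponds to $W$, an echelon basis of $W$ shows that $w_{I(W)}\ne0$, and that $w_I=0$ unless $I\preceq I(W)$. By \eqref{mono},
\begin{equation}\label{fixed}
\Phi_{0,n}(w)=L_{0,n}(I(W))+O_w(1).
\end{equation}
The variable $\Psi_{0,n}(x)$ is a function of the path $Z_n(t):=S_{nt}/\sqrt n$, $0\le t\le1$. By Skorokhod's representation we may assume that $Z_n\to Z$ uniformly, almost surely. Lemma \ref{LA} with $\mathcal V=\{e_I\}$ shows that $L_Z(I)\ne0$ almost surely.

If $L_Z(I)<0$ for some $I\in\cI(x)$, then $\Psi_{0,n}(x)<0$ for large $n$ by \eqref{fixed}. This proves the upper bound. For the lower bound, note that $\cW(x)$ is bounded away from zero. So \eqref{mono} gives $\Psi_{0,n}(x)\ge\min_{0<j<d}S_n([j])-O_x(1)$, which is positive for large $n$ if $Z(1)\in\cC$. Finally, $\cC$ is open in $\fa$ and non-empty, so $P[Z(1)\in\cC]>0$. \hfill$\square$

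\subsection{Proof of Theorem \ref{T3}(b)}

We use two published results.

\emph{Parametric subspace theorem} (\cite{FW}; in this form \cite[Theorem 3 and Section 1.5]{BrS}). Let $h'\in\mathrm{GL}_N(\R)$ have algebraic entries, and let $(A_T)_{T\ge0}$ be a one-parameter semigroup of positive diagonal matrices. Let $\lambda_1$ denote the length of a shortest non-zero lattice vector. Then
$$
\lim_{T\to\infty}\frac1T\log\lambda_1(A_Th'\Z^N)=\min_{k,\,\xi}\ \lim_{T\to\infty}\frac1{kT}\log|A_Th'\xi| ,
$$
where $1\le k\le N$ and $\xi$ runs over the non-zero decomposable vectors of $\bigwedge^k\Z^N$.

\emph{Unstable vectors} (\cite[Proposition 2.2]{SY}, based on Kempf's theorem). Let $\xi\ne0$ be a rational vector in a representation of $\SL_d$ defined over $\mathbb Q$, with $0$ in the closure of its orbit. Then there are $h_0\in\SL_d(\mathbb Q)$, integers $k_i\ge0$ and constants $c_1,c_2>0$ such that
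\begin{equation}\label{kempf}
\prod_{0<i<d}|gh_0e_{[i]}|^{k_i}\le c_1|g\xi|^{c_2}\qquad\text{for all }g\in\SL_d(\R).
\end{equation}
In \cite{SY} the left side is $|gh_0v|$ for a highest weight vector $v$. The two expressions are comparable by the Iwasawa decomposition.

Let $x=h\Z^d$ with $h$ algebraic. Let $\varphi:[0,1]\to\fa$ be continuous, with $\varphi(0)=0$ and $L_\varphi(I)>0$ for all $I\in\cI(x)$. We claim that
\begin{equation}\label{claim}
\liminf_{T\to\infty}\frac1T\min_{w\in\cW(x)}\max_I\big(\log|w_I|+TL_\varphi(I)\big)\ge0 .
\end{equation}
Granting this, in the coupling of part (a) we have $\liminf_n\Psi_{0,n}(x)/\sqrt n\ge0$ on an event of probability $\theta(x)$. By \eqref{noatom}, $\liminf_n\theta_n(x)\ge\theta(x)$. Part (a) and Theorem \ref{T1} then finish the proof.

Suppose that \eqref{claim} fails for the vectors of some rank $j$. Let $A_T$ act on $\bigwedge^j\R^d$ by $A_Te_I:=e^{TL_\varphi(I)}e_I$. Apply the subspace theorem with $h'=\bigwedge^jh$. It yields a non-zero $\xi\in\bigwedge^k(\bigwedge^j\Z^d)$ and $c>0$ such that $|A_Th\xi|\le e^{-cT}$ for large $T$.

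Fix $\delta>0$ and a finite subset of $\cW(x)$. By Donsker's theorem and \eqref{low}, for all large $n$ the following has positive probability: $\sup|Z_n-\varphi|\le\delta$, and $\log|g_{0,n}w|\ge\Phi_{0,n}(w)-2(\log n)^6$ for every $w$ in the subset. Let $\delta$ decrease to zero and the subset increase to $\cW(x)$, both slowly. By \eqref{up} and \eqref{fixed}, we obtain deterministic $\gamma_n\in B$ with
$$
\Big\|\big({\textstyle\bigwedge^j}\gamma_n\big)A_{\sqrt n}^{-1}\Big\|\le e^{o(\sqrt n)},\qquad\quad|\gamma_nw|\to\infty\ \text{ for each }w\in\cW(x).
$$
The first property gives $|\gamma_nh\xi|\to0$, so \eqref{kempf} applies to $\xi$. Take $g=\gamma_nh$ there. The right side tends to zero. Each $hh_0e_{[i]}$ is a non-zero multiple of an element of $\cW(x)$, so the left side is bounded below. This contradiction proves \eqref{claim}. \hfill$\square$

\subsection{Proof of Corollary \ref{C1}}

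We must decide when $\theta(x)=1$. Let $I=I(W)$ and $j=\dim W$, so that $\dim(W\cap F_i)=|I\cap[i]|$.

Suppose that $|I\cap[i]|\le ij/d$ for all $i$. Let $u$ be uniform on $[0,1)$, and put
$$
J:=\big\{i\in[d]:\ \lfloor u+ij/d\rfloor>\lfloor u+(i-1)j/d\rfloor\big\}.
$$
Then $|J\cap[i]|=\lfloor u+ij/d\rfloor$, so $|J|=j$ and $J\preceq I$. Each index belongs to $J$ with probability $j/d$, so $s(J)$ has mean zero for every $s\in\fa$. By \eqref{mono}, $L_Z(I)\ge0$, and we have seen that $L_Z(I)\ne0$ almost surely. So \eqref{pencil} implies $\theta(x)=1$.

Suppose instead that $|I\cap[i]|>ij/d$ for some $i$. Then $s:=\frac id\mathbf 1_{[d]}-\mathbf 1_{[i]}\in\fa$ has $s(J)<0$ for all $J\preceq I$. By \eqref{mono}, $L_\varphi(I)<0$ for all paths $\varphi$ close to $t\mapsto ts$. Hence $\theta(x)<1$. \hfill$\square$

\subsection{Proof of Proposition \ref{P1}}

For $d=2$ we have $L_{0,n}(\{1\})=Y_n$ and $L_{0,n}(\{2\})=Y_n-2\min_{0\le k\le n}Y_k$, which gives \eqref{d2}.

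For $T>0$ we have $\psi_{x_\xi}(T,-T)\ge T-O_\xi(1)$. Moreover $\psi_{x_\xi}(-T,T)\le-\varepsilon T$ exactly when
$$
|q|\le e^{(1-\varepsilon)T},\qquad|q\xi-p|\le e^{-(1+\varepsilon)T}
$$
has a non-zero integer solution. This happens for some $\varepsilon>0$ and arbitrarily large $T$ if and only if $\xi$ is rational or has irrationality exponent larger than $2$. So (a) follows from Theorem \ref{T2}.

If $\xi$ is rational, then $\{1\}\in\cI(x_\xi)$, and both bounds in Theorem \ref{T3}(a) equal $\frac12$. This proves (b).

For (c), choose integers $p_k$ and $q_k\ge2$ with $|q_k\xi-p_k|\le q_k^{-k^2}$, and put $n_k:=\lceil(k\log q_k)^2\rceil$. Then $\log q_k=o(\sqrt{n_k})$ and $\log|q_k\xi-p_k|/\sqrt{n_k}\to-\infty$. By \eqref{d2} and Donsker's theorem, $\limsup_k\theta_{n_k}(x_\xi)\le\frac12$. The matching lower bound is in Theorem \ref{T3}(a). \hfill$\square$

\subsection{Proof of Proposition \ref{P2}}

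For $x=\Z^d$, every $[j]$ belongs to $\cI(x)$, and $L_Z([j])=Z(1)([j])$. By \eqref{mono}, $\theta(x)=P[Z(1)\in\cC]$. For almost every $s\in\fa$, exactly one cyclic shift of $s$ lies in $\cC$, namely the one that starts just after the minimum of the partial sums. In the isotropic case the law of $Z(1)$ is invariant under these shifts, so the probability is $1/d$.

In (b), the numbers $1,\sqrt2,\sqrt3$ are linearly independent over $\mathbb Q$, so no proper $x$-rational subspace contains $F_1$. The line $\R e_2$ is $x$-rational. Hence $\cI(x)=\{\{2\},\{3\},\{2,3\}\}$. By the proof of Corollary \ref{C1}, the last two positions impose no condition, so $\theta(x)=P[L_Z(\{2\})>0]$.

Normalize $\Sigma$ to be the identity and put $Y:=(Z_1-Z_2)/2$, where subscripts now denote coordinates. Then $Y$ is independent of $Z_3$, and
$$
L_Z(\{2\})=-\tfrac12Z_3(1)+Y(1)-2\min_{t\le1}Y(t).
$$
By Pitman's theorem \cite{Pi}, this has the law of $N/\sqrt6+R/\sqrt2$, where $N$ is standard normal and $R$ is the length of an independent standard normal vector in $\R^3$. The ratio $\sqrt3N/R$ has Student's distribution with three degrees of freedom. Therefore
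$$
\theta(x)=P\big[\sqrt3N/R>-3\big]=\frac12+\frac1\pi\Big(\frac{\sqrt3}4+\frac\pi3\Big)=\frac56+\frac{\sqrt3}{4\pi}.\eqno\square
$$

\end{document}
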